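\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\h}{{\sf h}}
\newcommand{\A}{{\sf A}}
\newcommand{\Ob}{{\sf O}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ppi}{\boldsymbol\pi}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\lip}{{\rm lip}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\ric}{{\rm ric}}
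\newcommand{\G}{\mathbf\Gamma_2}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\sg}{\mathfrak s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Second order regularity for the Hamilton--Jacobi equation and the Raychaudhuri identity in $\RCD(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove two results on optimal transport between absolutely continuous measures in an arbitrary $\RCD(K,\infty)$ space.
\begin{itemize}
\item[-] Outside a set of arbitrarily small measure, Kantorovich potentials and their Hopf--Lax evolutions agree with functions having bounded Laplacian. In particular they have a Hilbert--Schmidt Hessian almost everywhere.
\item[-] Along almost every geodesic, the second derivative of the logarithm of the density \emph{equals} the squared norm of this Hessian plus the measure-valued Ricci tensor, singular part included.
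\end{itemize}
It follows that the Otto--Villani formula for the Hessian of the entropy holds as an identity along every geodesic with endpoints of finite entropy. Neither a dimension bound nor local compactness is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

Ricci curvature measures how volume is distorted along geodesics. Consider a Riemannian manifold with measure $\mm=e^{-V}{\rm vol}$, weighted Laplacian $\Delta$ and weighted Ricci tensor ${\rm Ric}_V$. Let $(\varphi_t)$ be a smooth solution of the Hamilton--Jacobi equation
\begin{equation}\label{eq:hj}
\partial_t\varphi_t+\tfrac12|\nabla\varphi_t|^2=0
\end{equation}
and let $\mu_t=\rho_t\mm$ be transported by $\nabla\varphi_t$. Along each characteristic $\gamma$ one has the \emph{Raychaudhuri equation}
\begin{equation}\label{eq:ray-smooth}
\frac{\d^2}{\d t^2}\log\rho_t(\gamma_t)=\Big(|\Hess\varphi_t|^2+{\rm Ric}_V(\nabla\varphi_t,\nabla\varphi_t)\Big)(\gamma_t),
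\end{equation}
where the norm is the Hilbert--Schmidt one. Averaging over the characteristics gives the formula of Otto and Villani \cite{OV} for the entropy $\Ent(\rho\mm)=\int\rho\log\rho\,\d\mm$:
\begin{equation}\label{eq:ov-smooth}
\frac{\d^2}{\d t^2}\Ent(\mu_t)=\int|\Hess\varphi_t|^2+{\rm Ric}_V(\nabla\varphi_t,\nabla\varphi_t)\,\d\mu_t .
\end{equation}
Potentials coming from optimal transport are not smooth, but on a manifold they can be handled through Alexandrov's theorem and Jacobi fields \cite{CMS}.

The synthetic theory of Lott--Villani and Sturm \cite{LV,St} retains only an inequality from \eqref{eq:ov-smooth}, namely the $K$-convexity of the entropy. On $\RCD(K,\infty)$ spaces \cite{AGSb,AGMR}, Gigli \cite{Gig18}, building on work of Savar\'e \cite{Sav}, later constructed a Hessian and a measure-valued Ricci tensor by means of the heat flow and Bochner's formula. There are thus two notions of Ricci curvature on these spaces: a Lagrangian one, read from the densities $\rho_t$, and an Eulerian one. They obey the same lower bounds, whether constant \cite{AGSb,AGSc} or lower semicontinuous \cite{BHS}. As far as we know, the \emph{identities} \eqref{eq:ray-smooth} and \eqref{eq:ov-smooth} have not been established, even for Ricci limit spaces.

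The first difficulty is to give a meaning to $\Hess\varphi_t$. In finite dimension, Gigli and Mosconi \cite{GM} combined Laplacian comparison with an obstacle problem to build intermediate Kantorovich potentials with bounded Laplacian, which were used in \cite{MS22} to bound Jacobians. In the same setting, Gigli and Tamanini \cite{GT} proved Hessian estimates along entropic approximations of geodesics. Laplacian comparison fails in infinite dimension, and the second order regularity results available on the Wiener space \cite{FU,BK,FN} rely on its linear structure. On general $\RCD(K,\infty)$ spaces, Gigli, Tamanini and Trevisan \cite{GTT} showed by vanishing viscosity that the Hopf--Lax semigroup
\[
Q_tf(y):=\inf_{x\in\X}\Big\{f(x)+\frac{\sfd^2(x,y)}{2t}\Big\}
\]
propagates upper bounds on the Laplacian. Their estimate is our starting point. It requires such a bound on the initial datum, however, and a Kantorovich potential comes with none.

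\medskip
\noindent\textbf{Main contributions}. Throughout the paper, $(\X,\sfd,\mm)$ is an $\RCD(K,\infty)$ space with ${\rm supp}\,\mm=\X$, the measures $\mu_0,\mu_1\in\mathscr P_2(\X)$ are absolutely continuous, and $\ppi$ is the optimal geodesic plan joining them. We write $\mu_t=(\e_t)_*\ppi=\rho_t\mm$, where $\e_t(\gamma)=\gamma_t$. We fix a Kantorovich potential, that is, a Borel function $\varphi_0:\X\to\R\cup\{+\infty\}$ such that $\varphi_t:=Q_t\varphi_0$ satisfies
\begin{equation}\label{eq:char}
\varphi_t(\gamma_t)=\varphi_0(\gamma_0)+\tfrac t2|\dot\gamma|^2\in\R\qquad\forall t\in[0,1]
\end{equation}
for $\ppi$-a.e.\ $\gamma$. Geodesics satisfying \eqref{eq:char} are called characteristics. Our first result is a dimension-free substitute for Alexandrov's theorem.

\begin{Theorem}\label{thm:1}
For every $t\in[0,1]$ and $\delta>0$ there is a bounded Lipschitz function $v$, belonging to $D(\Delta)$ up to an additive constant, such that
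\[
\Delta v\in L^\infty(\mm)\qquad\text{and}\qquad\mu_t(\{v\neq\varphi_t\})<\delta .
\]
\end{Theorem}

We abbreviate Gigli's Ricci measure $\Ric(\nabla v,\nabla v)$ to $\Ric(\nabla v)$ and write its Lebesgue decomposition as $\ric(\nabla v)\,\mm+\Ric^s(\nabla v)$. A single $\mm$-negligible set $\Z$ carries all these singular parts. By locality, Theorem \ref{thm:1} defines $\Delta\varphi_t$, $\Hess\varphi_t$ and $\ric(\nabla\varphi_t)$ at $\mu_t$-almost every point.

\begin{Theorem}[Theorem \ref{thm:ray}]\label{thm:2}
For $\ppi$-a.e.\ $\gamma$ the function $t\mapsto\log\rho_t(\gamma_t)$ has a continuous semiconvex version $\ell_\gamma$, and
\[
\ell_\gamma'=-\Delta\varphi_t(\gamma_t),\qquad
\ell_\gamma''=\Big(|\Hess\varphi_t|^2+\ric(\nabla\varphi_t)\Big)(\gamma_t)\,\d t+\sg_\gamma .
\]
Here $\sg_\gamma\geq0$ is a singular measure concentrated on $\{t:\gamma_t\in\Z\}$. The superposition of the measures $\sg_\gamma$ is the singular part of the Ricci tensor weighted by the density, as in \eqref{eq:super}.
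\end{Theorem}

\begin{Theorem}[Theorem \ref{thm:ov}]\label{thm:3}
If $\mu_0,\mu_1$ have finite entropy, then $t\mapsto\Ent(\mu_t)$ is $C^1$ on $(0,1)$, its derivative is locally absolutely continuous, and
\[
\frac{\d^2}{\d t^2}\Ent(\mu_t)=\int|\Hess\varphi_t|^2\,\d\mu_t+\int\rho_t\,\d\Ric(\nabla\varphi_t)\qquad\text{for a.e. }t .
\]
\end{Theorem}

In the last integral, which is defined in \eqref{eq:ricterm}, the values of $\rho_t$ on $\Z$ are obtained by mollification with the heat flow. To our knowledge, Theorems \ref{thm:2} and \ref{thm:3} are new in finite dimension as well. They concern the trace of the Riccati equation; we do not construct Jacobi fields.

\medskip
The proofs rest on two ideas. The first produces the Laplacian bound needed to start the estimate of \cite{GTT}. The backward characteristics of $Q_\tau\varphi_0$ may compress $\mm$ without limit. We forbid compression beyond a factor $\Lambda$. The Lagrange multiplier of this constraint changes $\varphi_0$ only on a set of measure $O(1/\Lambda)$, while the Hopf--Lax evolution of the modified datum has Laplacian at most $(\log\Lambda+C)/\tau$. This is done in Section \ref{sec:constraint}.

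The second idea is what gives equalities. An obstacle problem, in the spirit of \cite{GM}, yields functions $v_t$ with bounded Laplacian that agree with $\varphi_t$ along most characteristics. Elsewhere they solve \eqref{eq:hj} only up to an error $R_t$, and the Laplacian of $R_t$ enters the second derivative of the entropy. Since $\rho_t$ has no regularity, this term could leave a defect. In Section \ref{sec:regularized} we rule this out by comparing $R_t$ with the gap between the forward and backward regularized potentials. Sections \ref{sec:ray} and \ref{sec:entropy} contain the proofs of the two identities.

\section{Preliminaries}

\subsection{Second order calculus on \texorpdfstring{$\RCD$}{RCD} spaces}

We refer to \cite{AGSa,AGSb,AGMR} for Sobolev calculus, the Laplacian and the heat flow $\h_\sigma=e^{\sigma\Delta}$. The space $\X$ is a length space, $\mm$ is finite on bounded sets, and Sobolev functions with zero gradient are constant. The heat flow preserves mass and acts on bounded Borel functions by $\h_\sigma g(x)=\int g\,\d\h_\sigma\delta_x$, with $\h_\sigma\delta_x\rightharpoonup\delta_x$ as $\sigma\downarrow0$. For $g\in L^\infty$, $\sigma\in(0,1]$ and Lipschitz $f\in W^{1,2}$ we have
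\begin{equation}\label{eq:heat}
\Lip(\h_\sigma g)\leq c_K\sigma^{-1/2}\|g\|_\infty,\qquad
(\lip\,\h_\sigma f)^2\leq e^{-2K\sigma}\h_\sigma|\nabla f|^2\quad\text{everywhere},
\end{equation}
where $\lip$ is the local Lipschitz constant. We shall use the spaces
\[
\V:=W^{1,2}\cap L^1\cap L^\infty,\qquad \W:=\R+(W^{1,2}\cap L^\infty),\qquad
\T:=\R+\{f\in D(\Delta)\cap L^\infty:\Delta f\in L^\infty\},
\]
and $\Lip_{{\sf bs},+}$, the set of non-negative Lipschitz functions with bounded support. For $f\in\W$, the notation $\Delta f\leq C$ means
\[
-\int\la\nabla f,\nabla\zeta\ra\,\d\mm\leq C\int\zeta\,\d\mm\qquad\forall\zeta\in\V,\ \zeta\geq0 .
\]
Differentiating $\sigma\mapsto\int f\,\h_\sigma\zeta\,\d\mm$ shows that this is equivalent to $\h_\sigma f\leq f+C\sigma$ for all $\sigma>0$.

Endow $D(\Delta)$ with the graph norm. By \cite[Corollary 3.3.9 and Theorem 3.6.7]{Gig18}, the \textbf{Hessian} is a continuous linear map from $D(\Delta)$ to $L^2$ tensors. The \textbf{Ricci tensor} $f\mapsto\Ric(\nabla f)$ is a continuous quadratic map from $D(\Delta)$ to finite measures with the total variation norm, and $\Ric(\nabla f)\geq K|\nabla f|^2\mm$. In particular $\Ric^s\geq0$. Since $D(\Delta)$ is separable, one $\mm$-negligible Borel set $\Z$ carries every $\Ric^s(\nabla f)$. We put
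\[
\G(f):=|\Hess f|^2\mm+\Ric(\nabla f).
\]

Every $\zeta\in\W$ has a quasi-continuous representative $\tilde\zeta$, and convergence in $W^{1,2}$ implies convergence quasi everywhere (q.e.) along a subsequence. For $f\in\T$ the measure $\G(f)$ does not charge polar sets, $|\nabla f|^2\in W^{1,2}\cap L^\infty$ with $|\nabla|\nabla f|^2|\leq2|\Hess f||\nabla f|$, and
\begin{equation}\label{eq:ibp}
\int\tilde\zeta\,\d\G(f)=\int-\tfrac12\la\nabla\zeta,\nabla|\nabla f|^2\ra+\Delta f\,\big(\la\nabla\zeta,\nabla f\ra+\zeta\Delta f\big)\,\d\mm\qquad\forall\zeta\in\W .
\end{equation}
For test functions, such as $\h_\sigma f$, these facts are in \cite[Lemmas 2.6 and 3.2]{Sav} and \cite{Gig18}. They extend to $\T$ by letting $\sigma\downarrow0$, using the Lipschitz bound in the next lemma.

\begin{Lemma}\label{le:T}
The following hold.
\begin{itemize}
\item[(i)] Every $f\in\T$ has a representative with $\Lip(f)\leq c_K(\|f\|_\infty+2\|\Delta f\|_\infty)$, and $(\lip\,f)^2\leq\widetilde{|\nabla f|^2}$ q.e.
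\item[(ii)] If $f_1,f_2\in\T$, then $\mm$-a.e.\ on $\{f_1=f_2\}$ their gradients, Laplacians and Hessians agree, and $\ric(\nabla f_1)=\ric(\nabla f_2)$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Write $f=\h_\sigma f-\int_0^\sigma\h_r\Delta f\,\d r$. By \eqref{eq:heat}, the integral has Lipschitz constant at most $2c_K\sqrt\sigma\|\Delta f\|_\infty$. Taking $\sigma=1$ gives the first claim. Letting $\sigma\downarrow0$ gives $(\lip\,f)^2\leq\liminf_\sigma\h_\sigma|\nabla f|^2$ everywhere. This proves the second claim, since $\h_\sigma|\nabla f|^2\to|\nabla f|^2$ in $W^{1,2}$.

(ii) Let $g=f_1-f_2$ and $Y=\{\widetilde{|\nabla g|^2}=0\}$, which contains $\mm$-almost all of $\{g=0\}$. The functions $\zeta_\eps=(1-|\nabla g|^2/\eps^2)^+$ belong to $\W$, and
\[
|\nabla\zeta_\eps||\nabla g|\leq2|\Hess g|\,1_{\{0<|\nabla g|<\eps\}}\to0\qquad\text{in }L^2 .
\]
Hence $\int\eta\zeta_\eps\Delta g\,\d\mm=-\int\la\nabla(\eta\zeta_\eps),\nabla g\ra\,\d\mm\to0$ for all $\eta\in\V$, so $\Delta g=0$ a.e.\ on $Y$. Inserting $\zeta_\eps$ in \eqref{eq:ibp} now gives $\G(g)(Y)=0$. Both $|\Hess g|^2\mm$ and $\Ric(\nabla g)$ are non-negative on $Y$, so both vanish there. To conclude, apply the Cauchy--Schwarz inequality to the non-negative form $\Ric(\nabla f)-K|\nabla f|^2\mm$ on Borel subsets of $Y$.
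\end{proof}

Elements of $\T$ will always be identified with their Lipschitz representatives.

\subsection{Optimal transport and the Hopf--Lax semigroup}

The heat flow satisfies $W_2(\h_\sigma\delta_x,\h_\sigma\delta_y)\leq e^{-K\sigma}\sfd(x,y)$. For $\mu,\nu\in\mathscr P_2(\X)$ of finite entropy it also satisfies the \textbf{evolution variational inequality} \cite{AGSb,AGMR}
\begin{equation}\label{eq:evi}
\limsup_{\sigma\downarrow0}\frac{W_2^2(\h_\sigma\mu,\nu)-W_2^2(\mu,\nu)}{2\sigma}\leq\Ent(\nu)-\Ent(\mu)-\frac K2W_2^2(\mu,\nu).
\end{equation}
The entropy never takes the value $-\infty$ on $\mathscr P_2(\X)$ and is $K$-convex along every geodesic.

If $\mu_0,\mu_1$ have bounded densities and supports, the densities $\rho_t$ are uniformly bounded \cite{Raj}. In general, the optimal geodesic plan between absolutely continuous measures is unique and induced by a map \cite[Corollary 1.4]{RS}. Applying this on $[0,t]$ and $[t,1]$ shows that each $\e_t$ is injective on a set of full $\ppi$-measure. Thus, for a bounded Borel function $f\geq0$ on the space of geodesics, the density $\rho^f_t$ of $(\e_t)_*(f\ppi)$ satisfies
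\begin{equation}\label{eq:subplan}
\rho_t^f(\gamma_t)=f(\gamma)\,\rho_t(\gamma_t)\qquad\text{for $\ppi$-a.e. }\gamma .
\end{equation}

For $M\in\R$, let $\mathcal S_M$ be the class of functions $u$ such that $M-u\in\Lip_{{\sf bs},+}$ and $\Delta u\leq C$ for some $C\geq0$. We write $K^-=\max\{0,-K\}$.

\begin{Lemma}\label{le:hl}
Let $u\in\mathcal S_M$ be $L$-Lipschitz with $\Delta u\leq C$, and let $\tau,\tau'>0$. Then $Q_\tau u\in\mathcal S_M$ is $L$-Lipschitz, $|Q_\tau u-Q_{\tau'}u|\leq\frac{L^2}2|\tau-\tau'|$, and
\begin{equation}\label{eq:contr}
\Delta Q_\tau u\leq C+K^-\tau L^2 .
\end{equation}
Moreover, at every point $\lip\,Q_\tau u$ equals the descending slope of $Q_\tau u$, and
\begin{equation}\label{eq:semiconc}
Q_{\tau'}u\leq Q_\tau u-\frac{\tau'-\tau}2(\lip\,Q_\tau u)^2+\frac{L^2}{2\tau'}(\tau'-\tau)^2 .
\end{equation}
\end{Lemma}

Estimate \eqref{eq:contr} is that of \cite[Proposition 4.3]{GTT}, stated there for test functions. For rougher data we use the argument of \cite{MS21,Gig23}, which is based on Kuwada's duality \cite{Kuw}.

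\begin{proof}
Let $D(y)$ be the supremum of $\limsup_n\sfd(x_n,y)$ over minimizing sequences for $Q_\tau u(y)$. In a length space, both slopes of $Q_\tau u$ equal $D/\tau$, which is at most $L$, and \eqref{eq:hj} holds with $\lip$ in place of the gradient; see \cite[Section 3]{AGSa}. This gives the Lipschitz bounds. Testing with the same minimizing sequences gives $Q_{\tau'}u\leq Q_\tau u+\frac{D^2}2(\frac1{\tau'}-\frac1\tau)$, which implies \eqref{eq:semiconc}.

The $W_2$-contraction gives $\h_\sigma Q_\tau u(y)-\h_\sigma u(x)\leq e^{-2K\sigma}\sfd^2(x,y)/(2\tau)$. Hence
\[
\h_\sigma Q_\tau u\leq Q_{\tau e^{2K\sigma}}(\h_\sigma u)\leq Q_{\tau e^{2K\sigma}}u+C\sigma\leq Q_\tau u+(C+K^-\tau L^2)\sigma .
\]
Finally, $Q_\tau u\leq M$, with equality at distance larger than $2\tau L$ from $\{u<M\}$.
\end{proof}

\section{Laplacian bounds from a constraint on the density}\label{sec:constraint}

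The next result replaces Laplacian comparison. Its proof uses transport under a density constraint, whose Lagrange multiplier is familiar as a pressure \cite{DMSV}. We reduce to a balanced problem by adding a point, following Caffarelli and McCann \cite{CM}. Bounding the Laplacian of a potential through the entropy goes back to \cite{Gig15}.

\begin{Proposition}\label{pro:constraint}
Let $A\subset\X$ be compact with $\mm(A)>0$, let $\psi\in C(A)$, $M\geq\max|\psi|$ and $\tau,\delta>0$. Then there is $p\in C(A)$ with $p\geq0$ and $\mm(\{p>0\})\leq\delta$ such that
\[
u(y):=M\wedge\min_{x\in A}\Big\{\psi(x)+p(x)+\frac{\sfd^2(x,y)}{2\tau}\Big\}
\]
belongs to $\mathcal S_M$.
\end{Proposition}

\begin{proof}
\textbf{Construction of $p$}. Put $c(x,y)=\psi(x)+\sfd^2(x,y)/(2\tau)$. The set $B=\{y:\min_Ac(\cdot,y)\leq M\}$ is closed and bounded, and contains $A$. Choose $\Lambda>1$ with $\Lambda\mm(A)>\mm(B)$ and $\mm(B)\leq\Lambda\delta$. Add an isolated point $*$ to $B$ and set $c(x,*)=0$. Let $\alpha$ be an optimal plan for the bounded continuous cost $c$ between
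\[
\Lambda\mm|_A\qquad\text{and}\qquad\mm|_B+\big(\Lambda\mm(A)-\mm(B)\big)\delta_* .
\]
By Kantorovich duality \cite[Theorem 5.10]{Vil}, there is $p$ such that $U(y):=\min_A(p+c(\cdot,y))$ satisfies $U(y)=p(x)+c(x,y)$ for $\alpha$-a.e.\ $(x,y)$. The functions $c(\cdot,y)$ are equicontinuous, so we may take $p\in C(A)$. We normalize $U(*)=\min p=0$. Then $\alpha$ sends no mass from $\{p>0\}$ to $*$, whence $\Lambda\mm(\{p>0\})\leq\mm(B)$.

The same formula defines $U$ on all of $\X$. We have $u=M\wedge U$ and $\{U<M\}\subset B$, so $M-u\in\Lip_{{\sf bs},+}$.

\smallskip
\noindent\textbf{Laplacian bound on $B$}. Let $U'=U\wedge\max\{M,\sup_BU\}\in\W$. Take $\eta\in\V$ non-negative, vanishing outside $B$, with $\int\eta\,\d\mm=1$. The plan $\eta(y)\,\alpha|_{A\times B}$ has second marginal $\mu=\eta\mm$; call $\nu$ its first marginal.

The first marginal $\beta$ of $\alpha|_{A\times B}$ satisfies $\beta\leq\Lambda\mm$, and $\nu=\bar\eta\beta$, where $\bar\eta(x)$ is the conditional mean of $\eta(y)$ given $x$. Jensen's inequality gives
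\[
\Ent(\nu)\leq\int\bar\eta\log\bar\eta\,\d\beta+\log\Lambda\leq\Ent(\mu)+\log\Lambda .
\]
On $A\times\X$ we have $U'(y)-(\psi+p)(x)\leq\sfd^2(x,y)/(2\tau)$, with equality $\alpha$-a.e.\ on $A\times B$. Therefore
\[
\int(\h_\sigma U'-U')\,\eta\,\d\mm\leq\frac{W_2^2(\h_\sigma\mu,\nu)-W_2^2(\mu,\nu)}{2\tau}.
\]
Divide by $\sigma$ and use \eqref{eq:evi}. By homogeneity, for every non-negative $\eta\in\V$ vanishing outside $B$,
\begin{equation}\label{eq:onB}
-\int\la\nabla U',\nabla\eta\ra\,\d\mm\leq C\int\eta\,\d\mm,\qquad C:=\frac1\tau\Big(\log\Lambda+\frac{K^-}2({\rm diam}\,B)^2\Big).
\end{equation}

\noindent\textbf{Truncation}. Given any non-negative $\zeta\in\V$, apply \eqref{eq:onB} to $\eta=\zeta\theta_\eps$, where $\theta_\eps=1\wedge\eps^{-1}(M-U')^+$. Since $\la\nabla U',\nabla\theta_\eps\ra\leq0$, we get $-\int\theta_\eps\la\nabla U',\nabla\zeta\ra\,\d\mm\leq C\int\zeta\,\d\mm$. Letting $\eps\downarrow0$ gives $\Delta u\leq C$.
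\end{proof}

We now apply this at both ends of the geodesic.

\begin{Definition}[Regular sets]\label{def:reg}
Let $I=[a,b]\subset(0,1)$ with $a<b$. A Borel set $\Gamma$ of characteristics is regular on $I$ if:
\begin{itemize}
\item[(i)] its curves lie in a bounded set, and $(\e_t)_*(\ppi|_\Gamma)\leq C\mm$ for some $C$ and all $t\in[0,1]$;
\item[(ii)] there are $M>0$ and $u_0,u_1\in\mathcal S_M$ such that, for $t\in I$, the functions
\[
\phi^+_t:=Q_{t-a/2}\,u_0,\qquad\phi^-_t:=-Q_{(1+b)/2-t}\,u_1
\]
satisfy $\phi_t^-\leq\phi_t^+$ on $\X$, and $\phi^-_t(\gamma_t)=\varphi_t(\gamma_t)=\phi_t^+(\gamma_t)$ for all $\gamma\in\Gamma$.
\end{itemize}
\end{Definition}

\begin{Proposition}\label{pro:reg}
For every $I$ and $\delta\in(0,1)$ there is a set $\Gamma$ regular on $I$ with $\ppi(\Gamma)>1-\delta$. Consequently, $\ppi$ is concentrated on a countable disjoint union of sets regular on $I$.
\end{Proposition}

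\begin{proof}
By Lusin's theorem, there is a compact set $\Gamma_0$ of characteristics with $\ppi(\Gamma_0)>1-\delta/2$ on which $\gamma\mapsto\varphi_0(\gamma_0)$ is continuous and $\rho_0(\gamma_0),\rho_1(\gamma_1)$ are bounded. Then (i) holds, and $\varphi_i$ is continuous on the compact set $A_i=\e_i(\Gamma_0)$ for $i=0,1$. Let $M>0$ bound $|\varphi_t(\gamma_t)|$ on $[0,1]\times\Gamma_0$.

Apply Proposition \ref{pro:constraint} with $(A,\psi,\tau)$ equal to $(A_0,\varphi_0,\frac a2)$ and to $(A_1,-\varphi_1,\frac{1-b}2)$. This gives $(p_0,u_0)$ and $(p_1,u_1)$. As $\mu_0,\mu_1\ll\mm$, we can arrange that
\[
\Gamma:=\{\gamma\in\Gamma_0:p_0(\gamma_0)=p_1(\gamma_1)=0\}
\]
has measure larger than $1-\delta$. Since $p_i\geq0$ and $\varphi_1(y)-\varphi_0(x)\leq\sfd^2(x,y)/2$, the triangle inequality yields
\[
\phi_t^-\leq(-M)\vee\max_{y\in A_1}\Big\{\varphi_1(y)-\frac{\sfd^2(\cdot,y)}{2(1-t)}\Big\}
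\leq M\wedge\min_{x\in A_0}\Big\{\varphi_0(x)+\frac{\sfd^2(x,\cdot)}{2t}\Big\}\leq\phi^+_t .
\]
For $\gamma\in\Gamma$, using points of $\gamma$ as competitors in the infima gives $\phi_t^+(\gamma_t)\leq\varphi_t(\gamma_t)\leq\phi_t^-(\gamma_t)$. Thus (ii) holds. The last assertion follows because Borel subsets of regular sets are regular.
\end{proof}

\section{Regularized potentials}\label{sec:regularized}

\subsection{Construction}

The following obstacle problem is known in potential theory as partial balayage \cite{GS}. The bound on its Laplacian is a Lewy--Stampacchia inequality, compare \cite{GM}. We include a proof that does not need local compactness.

\begin{Lemma}\label{le:obstacle}
Let $f\in\Lip_{{\sf bs},+}$ satisfy $\Delta f\geq-C$ with $C\geq0$, and let $\lambda>0$. There is $U=\Ob_\lambda f\in\T\cap\V$ with $f\leq U\leq\|f\|_\infty$ such that:
\begin{itemize}
\item[(i)] $-C\leq\Delta U\leq\lambda$, and $\Delta U=\lambda$ a.e.\ on $\{U>f\}$;
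\item[(ii)] $\lambda\,\mm(\{U>f\})\leq C\,\mm(\{f>0\})$ and $\|\Delta U\|_{L^1}\leq2(C+\lambda)\,\mm(\{U>0\})$;
\item[(iii)] $U\leq W$ whenever $W\in\W$, $W\geq f$ and $\Delta W\leq\lambda$.
\end{itemize}
In particular $\|\Ob_\lambda f-\Ob_\lambda f'\|_\infty\leq\|f-f'\|_\infty$ for any two such obstacles.
\end{Lemma}

\begin{proof}
Let $U$ minimize $\int\frac12|\nabla U|^2+\lambda U\,\d\mm$ over $\{U\in\V:U\geq f\}$. A minimizer exists, because truncation at $\|f\|_\infty$ lowers the functional and makes minimizing sequences bounded in $W^{1,2}$.

Fix a non-negative $\zeta\in\V$. The competitors $U+\eps\zeta$ show that $J(\zeta):=\int\la\nabla U,\nabla\zeta\ra+\lambda\zeta\,\d\mm$ is non-negative. Next put $g=(f-U+\eps\zeta)^+\leq\eps\zeta$. The variational inequality for the competitor $U-\eps\zeta+g$ gives
\[
\eps J(\zeta)\leq J(g)=\int\la\nabla f+\eps\nabla\zeta-\nabla g,\nabla g\ra+\lambda g\,\d\mm\leq(C+\lambda)\int g\,\d\mm+\frac{\eps^2}4\int|\nabla\zeta|^2\,\d\mm .
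\]
Divide by $\eps$ and let $\eps\downarrow0$. We find $J(\zeta)=\int\kappa\zeta\,\d\mm$ with $0\leq\kappa\leq(C+\lambda)1_{\{U=f\}}$. Thus $\Delta U=\lambda-\kappa$ in duality with $\V$.

Testing with $1\wedge(U/\eps)$ and letting $\eps\downarrow0$ gives $\int_{\{U>0\}}(\lambda-\kappa)\,\d\mm\leq0$, hence the first bound in (ii). The function $(\h_\sigma U-U)/\sigma$ is bounded by $C+\lambda$, has zero integral, and is non-negative outside $\{U>0\}$. Its $L^1$ norm is therefore at most $2(C+\lambda)\mm(\{U>0\})$. In particular it is bounded in $L^2$, so $U\in D(\Delta)$. This proves (i) and (ii).

For (iii), the function $\zeta=(U-W)^+\in\V$ vanishes on $\{U=f\}$. Hence $\int|\nabla\zeta|^2\,\d\mm=\int\la\nabla(U-W),\nabla\zeta\ra\,\d\mm\leq0$, and $\zeta$ is constant. If this constant were positive, then $\Delta U=\lambda$ a.e.\ and $U>0$, contradicting $\int U\Delta U\,\d\mm\leq0$.
\end{proof}

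Fix a set $\Gamma$ regular on $I$. By Lemma \ref{le:hl} there is $C_0\geq0$ with $\Delta\phi_t^+\leq C_0$ and $\Delta\phi_t^-\geq-C_0$ for all $t\in I$. With $\lambda:=C_0+1$, define
\begin{equation}\label{eq:v}
v_t:=M-\Ob_\lambda(M-\phi^+_t),\qquad w_t:=\Ob_\lambda(M+\phi_t^-)-M,\qquad G_t:=v_t-w_t,
\end{equation}
and put $E_t:=\{v_t=\phi_t^+\}$ and $N_t:=\X\setminus E_t$. We call $v_t$ the \textbf{regularized potentials} of $\Gamma$. From now on, $C$ denotes constants that may depend on $\Gamma$ and $I$ but not on $t\in I$.

\begin{Proposition}\label{pro:v}
The functions $v_t$ are uniformly Lipschitz. The curve $t\mapsto v_t-M$ is bounded in $D(\Delta)$ and Lipschitz in $L^2\cap L^\infty$. For every $t\in I$ the set $N_t$ is open, has finite measure, and
\begin{gather}
\phi_t^-\leq w_t\leq v_t\leq\phi_t^+,\qquad|\Delta v_t|\leq\lambda,\qquad|\Delta w_t|\leq\lambda,\label{eq:order}\\
\Delta v_t=-\lambda\ \text{ and }\ \Delta G_t\leq-1\ \text{ a.e.\ on }N_t,\qquad G_t>0\ \text{ everywhere on }N_t .\label{eq:onN}
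\end{gather}
In particular, $v_t(\gamma_t)=\varphi_t(\gamma_t)$ and $G_t(\gamma_t)=0$ for all $\gamma\in\Gamma$.
\end{Proposition}

\begin{proof}
The regularity statements follow from Lemmas \ref{le:T}, \ref{le:hl} and \ref{le:obstacle}, since $\mm(\{v_t\neq M\})\leq C$. Lemma \ref{le:obstacle}(iii) with $W=M-\phi_t^-$ gives $v_t\geq\phi_t^-$. Applied next with $W=M+v_t$, it gives $w_t\leq v_t$. On $N_t$ we have $\Delta G_t\leq-\lambda+C_0=-1$ a.e.

Finally, let $x\in N_t$. As $N_t$ is open and $\Delta G_t$ is bounded, $\limsup_{r\downarrow0}\h_r\Delta G_t(x)\leq-1$. So for small $\sigma$,
\[
0\leq\h_\sigma G_t(x)=G_t(x)+\int_0^\sigma\h_r\Delta G_t(x)\,\d r<G_t(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
For $t\in(0,1)$, combine Propositions \ref{pro:reg} and \ref{pro:v}. For $t=1$, take $\Gamma_0,A_0,M$ as in the proof of Proposition \ref{pro:reg} and apply Proposition \ref{pro:constraint} to $(A_0,\varphi_0,1)$. The resulting $u\in\mathcal S_M$ satisfies $u(\gamma_1)=\varphi_1(\gamma_1)$ whenever $\gamma\in\Gamma_0$ and $p(\gamma_0)=0$. By Lemma \ref{le:obstacle}(ii), $v=M-\Ob_\lambda(M-u)$ agrees with $u$ outside a set of $\mm$-measure $O(1/\lambda)$. Since $\mu_1\ll\mm$, it suffices to take $\lambda$ large. The case $t=0$ is symmetric.
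\end{proof}

On $\{v=\varphi_t\}$, with $v\in\T$, we define $\nabla\varphi_t$, $\Delta\varphi_t$, $\Hess\varphi_t$ and $\ric(\nabla\varphi_t)$ to be the corresponding objects for $v$. By Theorem \ref{thm:1} and Lemma \ref{le:T}(ii), they are well defined $\mu_t$-a.e. The curve $t\mapsto v_t-M$ is weakly continuous in $D(\Delta)$, hence strongly measurable. We can therefore choose versions of these objects that are jointly measurable in $(t,x)$.

\subsection{The error in the Hamilton--Jacobi equation}

For a.e.\ $t\in(a,b)$ the derivative $\dot v_t$ exists in $L^2$. At such times we set
\[
R_t:=\dot v_t+\tfrac12|\nabla v_t|^2 .
\]
The next estimate says that the Laplacian of $R_t$ gives no mass to $\{G_t=0\}$. For Euclidean results of a similar flavor see \cite{APR}.

\begin{Proposition}\label{pro:defect}
Let $t$ be such a time. Then $R_t=0$ a.e.\ on $E_t$. Moreover, every bounded probability density $\rho$ concentrated on $\{G_t=0\}$ satisfies
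\begin{equation}\label{eq:defect}
\frac1\sigma\int|R_t|\,\h_\sigma\rho\,\d\mm\leq C(1+\|\rho\|_\infty),\qquad\lim_{\sigma\downarrow0}\frac1\sigma\int|R_t|\,\h_\sigma\rho\,\d\mm=0 .
\end{equation}
\end{Proposition}

\begin{proof}
We omit the index $t$ where possible.

\smallskip
\noindent\textbf{Difference quotients on $E$}. At every point of $E$ the function $v$ touches $\phi^+$ from below, so the descending slope of $\phi^+$ is at most $\lip\,v$. Lemmas \ref{le:hl} and \ref{le:T}(i) then give $(\lip\,\phi^+)^2\leq\widetilde{|\nabla v|^2}$ q.e.\ on $E$. Conversely, $\lip\,\phi^+\geq|\nabla\phi^+|=|\nabla v|$ a.e.\ on $E$. For small $h>0$ put
\[
P_h^\pm:=\frac{v_{t\pm h}-v_t}h\pm\frac12|\nabla v|^2-C_1h\ \in\W .
\]
On $E$ we have $v_{t\pm h}-v_t\leq\phi^+_{t\pm h}-\phi_t^+$. If $C_1$ is large enough, \eqref{eq:semiconc} thus yields
\begin{equation}\label{eq:onE}
P_h^+\leq0\ \text{ a.e.\ on }E,\qquad\tilde P_h^-\leq0\ \text{ q.e.\ on }E .
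\end{equation}
Also $|P_h^\pm|\leq C_2$, and $P_h^\pm+C_1h\to\pm R$ in $L^2$ as $h\downarrow0$. In particular $R=0$ a.e.\ on $E$.

\smallskip
\noindent\textbf{A differential inequality on $N$}. Let $\zeta\in\V$ be non-negative and zero a.e.\ on $E$. By \eqref{eq:order} and \eqref{eq:onN},
\[
\int\la\nabla(v_{t\pm h}-v_t),\nabla\zeta\ra\,\d\mm=-\int(\Delta v_{t\pm h}+\lambda)\zeta\,\d\mm\leq0 .
\]
The function $\la\nabla\zeta,\nabla v\ra+\zeta\Delta v$ vanishes a.e.\ on $E$ and has zero integral, while $\Delta v$ is constant on $N$. So \eqref{eq:ibp} reduces to $\frac12\int\la\nabla|\nabla v|^2,\nabla\zeta\ra\,\d\mm=-\int\tilde\zeta\,\d\G(v)$. Using also $\Delta G\leq-1$ on $N$, we obtain for all $k>0$
\begin{equation}\label{eq:sub}
\int\la\nabla(P_h^\pm-kG),\nabla\zeta\ra\,\d\mm\leq\mp\int\tilde\zeta\,\d\G(v)-k\int\zeta\,\d\mm .
\end{equation}

\noindent\textbf{Upper bound for $R$}. Let $k_0=1+K^-\sup_{s\in I}\Lip(v_s)^2$, so that $\G(v)\geq(1-k_0)\mm$. By \eqref{eq:onE} and $\mm(N)<\infty$, the function $\zeta=(P_h^+-k_0G)^+$ is admissible in \eqref{eq:sub}. It satisfies $\int|\nabla\zeta|^2\,\d\mm\leq-\int\zeta\,\d\mm$, so $\zeta=0$. Letting $h\downarrow0$ gives $R\leq k_0G$.

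\smallskip
\noindent\textbf{Lower bound for $R$}. Let $q=(P_h^--kG)^+\in\V$. By \eqref{eq:onE}, $\tilde q$ vanishes q.e.\ outside $N\cap\{G\leq C_2/k\}$. Set
\[
\omega_k:=|\G(v)|\big(N\cap\{G\leq C_2/k\}\big).
\]
This number does not depend on $h$ and is at most $C$. It tends to $0$ as $k\to\infty$, because $G>0$ at \emph{every} point of $N$.

For non-negative $\eta\in\W$, insert $\zeta=\eta\,(1\wedge q/\eps)$ in \eqref{eq:sub}. Discard the non-negative term containing $|\nabla q|^2$ and let $\eps\downarrow0$ to get
\[
\int\la\nabla q,\nabla\eta\ra\,\d\mm\leq\|\eta\|_\infty\,\omega_k .
\]
With $\eta=\|\rho\|_\infty-\h_r\rho$, this reads $\frac\d{\d r}\int q\,\h_r\rho\,\d\mm\leq\|\rho\|_\infty\omega_k$. Since $\{G=0\}\subset E$, we have $\int q\rho\,\d\mm=0$. Hence $\int q\,\h_\sigma\rho\,\d\mm\leq\sigma\|\rho\|_\infty\omega_k$.

\smallskip
\noindent\textbf{Conclusion}. Use $(P_h^-)^+\leq kG+q$, let $h\downarrow0$, and recall that $R\leq k_0G$. We find
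\[
\frac1\sigma\int|R|\,\h_\sigma\rho\,\d\mm\leq(k+k_0)\int\frac{\h_\sigma G-G}\sigma\,\rho\,\d\mm+\|\rho\|_\infty\omega_k .
\]
The integral on the right is at most $2\lambda$, so $k=1$ gives the first claim in \eqref{eq:defect}. As $\sigma\downarrow0$, the integral tends to $\int\rho\,\Delta G\,\d\mm$, which is zero by Lemma \ref{le:T}(ii). Letting first $\sigma\downarrow0$ and then $k\to\infty$ gives the second claim.
\end{proof}

\section{The Raychaudhuri equation}\label{sec:ray}

\subsection{Regular sets of geodesics}

Put $\A_\sigma:=\frac1\sigma\int_0^\sigma\h_r\,\d r$. By \eqref{eq:heat}, this operator maps $L^\infty$ into bounded Lipschitz functions.

\begin{Proposition}\label{pro:main}
Let $\Gamma$ be regular on $I$. Let $f\geq0$ be a bounded Borel function vanishing outside $\Gamma$ with $\int f\,\d\ppi=1$. Then $\mathcal E_f(t):=\Ent(\rho_t^f\mm)$ belongs to $C^{1,1}(I)$, and
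\begin{equation}\label{eq:main}
\mathcal E_f'(t)=-\int\Delta v_t\,\rho_t^f\,\d\mm\quad\forall t\in I,\qquad
\mathcal E_f''(t)=\lim_{\sigma\downarrow0}\int\A_\sigma\rho_t^f\,\d\G(v_t),
\end{equation}
where the limit is weak$^*$ in $L^\infty(I)$. Moreover, for a.e.\ $t\in I$ we have $|\nabla v_t|(\gamma_t)=|\dot\gamma|$ for $f\ppi$-a.e.\ $\gamma$.
\end{Proposition}

\begin{proof}
Write $\nu_t=\rho_t^f\mm$. These measures have uniformly bounded densities, and $\nu_t$ is concentrated on $\{G_t=0\}$.

\smallskip
\noindent\textbf{The velocity}. Since $f\ppi$ is a test plan, \cite[Lemma 5.3]{GT} gives the following. For a.e.\ $t$, the derivative $L_t(g):=\frac\d{\d s}\int g\,\d\nu_s\big|_{s=t}$ exists for all $g\in W^{1,2}$, and $|L_t(g)|\leq\int|\nabla g|(\gamma_t)|\dot\gamma|f\,\d\ppi$. If $(g_t)$ is absolutely continuous in $L^2$ and bounded in $W^{1,2}$, then $t\mapsto\int g_t\,\d\nu_t$ is absolutely continuous with derivative $\int\dot g_t\,\d\nu_t+L_t(g_t)$.

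Apply this to $v_t-M$. By \eqref{eq:char}, and since $R_t=0$ $\nu_t$-a.e., equality holds at $g=v_t-M$ in
\[
L_t(g)\leq\frac12\int|\nabla g|^2\,\d\nu_t+\frac12\int|\dot\gamma|^2f\,\d\ppi .
\]
Equality in Young's inequality gives $|\nabla v_t|(\gamma_t)=|\dot\gamma|$. The first variation in $g$ gives $L_t(g)=\int\la\nabla v_t,\nabla g\ra\,\d\nu_t$.

\smallskip
\noindent\textbf{An exact identity}. Let $D_\sigma(t):=\frac1\sigma\int(\h_\sigma v_t-v_t)\,\d\nu_t$. For every $t$, as $\sigma\downarrow0$, this converges boundedly to $D(t):=\int\Delta v_t\,\d\nu_t$. By the previous step $D_\sigma$ is absolutely continuous, and for a.e.\ $t$
\begin{align*}
\sigma D_\sigma'(t)&=\int\h_\sigma\dot v_t-\dot v_t+\la\nabla v_t,\nabla(\h_\sigma v_t-v_t)\ra\,\d\nu_t\\
&=\int\h_\sigma R_t\,\d\nu_t-\frac12\int|\nabla(\h_\sigma v_t-v_t)|^2\,\d\nu_t-\frac12\int\h_\sigma|\nabla v_t|^2-|\nabla\h_\sigma v_t|^2\,\d\nu_t .
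\end{align*}
The first two terms are $O(\sigma)$ uniformly in $t$ and $o(\sigma)$ for a.e.\ $t$. For the first, this is Proposition \ref{pro:defect}. For the second it follows from the spectral theorem, because $v_t-M$ is bounded in $D(\Delta)$.

For the third term, differentiate $r\mapsto\int\h_r\rho_t^f\,|\nabla\h_{\sigma-r}v_t|^2\,\d\mm$ and use \eqref{eq:ibp}:
\[
\frac12\int\h_\sigma|\nabla v_t|^2-|\nabla\h_\sigma v_t|^2\,\d\nu_t=\int_0^\sigma\!\!\int\h_r\rho^f_t\,\d\G(\h_{\sigma-r}v_t)\,\d r .
\]
The measures $\G(\h_sv_t)$ are uniformly bounded in total variation and converge in that norm to $\G(v_t)$ as $s\downarrow0$. We conclude that $D_\sigma'$ is bounded in $L^\infty(I)$ and that
\[
D'_\sigma(t)+\int\A_\sigma\rho_t^f\,\d\G(v_t)\to0\qquad\text{boundedly, for a.e. }t .
\]
So $D$ is Lipschitz, and $-D'$ is the weak$^*$ limit in \eqref{eq:main}.

\smallskip
\noindent\textbf{The first derivative}. It remains to show that $\mathcal E_f'=-D$. Let $s,t\in I$. By \eqref{eq:order} and the definition of $\phi^\pm$,
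\[
v_t(y)-\phi_s^+(x)\leq\frac{\sfd^2(x,y)}{2(t-s)}\quad\text{if }s<t,\qquad
\phi_s^-(x)-v_t(y)\leq\frac{\sfd^2(x,y)}{2(s-t)}\quad\text{if }s>t,
\]
with equality at $(x,y)=(\gamma_s,\gamma_t)$ for $\gamma\in\Gamma$. In both cases we get
\[
(t-s)\,D_\sigma(t)\leq\frac{W_2^2(\h_\sigma\nu_t,\nu_s)-W_2^2(\nu_t,\nu_s)}{2\sigma}.
\]
By \eqref{eq:evi}, $(t-s)D(t)\leq\mathcal E_f(s)-\mathcal E_f(t)+C(s-t)^2$. Exchanging $s$ and $t$ and using the continuity of $D$ gives $\mathcal E_f'=-D$.
\end{proof}

\subsection{Single geodesics}

For a regular set $\Gamma$, let $\rho_t^\Gamma$ be the density of $(\e_t)_*(\ppi|_\Gamma)$.

\begin{Theorem}[Raychaudhuri equation]\label{thm:ray}
For $\ppi$-a.e.\ $\gamma$ there is a continuous function $\ell_\gamma:[0,1]\to\R$, with $\ell_\gamma''\geq K|\dot\gamma|^2$, such that the following hold.
\begin{itemize}
\item[(i)] For every $t\in[0,1]$ we have $\ell_\gamma(t)=\log\rho_t(\gamma_t)$ for $\ppi$-a.e.\ $\gamma$. For every $t\in(0,1)$ we have $\ell'_\gamma(t)=-\Delta\varphi_t(\gamma_t)$ for $\ppi$-a.e.\ $\gamma$.
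\item[(ii)] For $\ppi$-a.e.\ $\gamma$, as measures on $(0,1)$,
\begin{equation}\label{eq:ray}
\ell_\gamma''=\Big(|\Hess\varphi_t|^2+\ric(\nabla\varphi_t)\Big)(\gamma_t)\,\d t+\sg_\gamma,
\end{equation}
where $\sg_\gamma\geq0$ is concentrated on the Lebesgue negligible set $\{t:\gamma_t\in\Z\}$.
\item[(iii)] Let $\Gamma$ be regular on $[a,b]$. As $\sigma\downarrow0$, the functions $(x,t)\mapsto\A_\sigma\rho_t^\Gamma(x)$ have a weak$^*$ limit $\hat\rho^\Gamma$ in $L^\infty(\Ric^s(\nabla v_t)\,\d t)$. For every bounded Borel function $\xi$ on $\X\times(a,b)$,
\begin{equation}\label{eq:super}
\int_\Gamma\int_{(a,b)}\xi(\gamma_t,t)\,\d\sg_\gamma(t)\,\d\ppi(\gamma)=\int_a^b\!\!\int\xi(\cdot,t)\,\hat\rho^\Gamma_t\,\d\Ric^s(\nabla v_t)\,\d t .
\end{equation}
\end{itemize}
\end{Theorem}

\begin{proof}
By Proposition \ref{pro:reg}, it suffices to argue on a set $\Gamma$ regular on an arbitrary interval $[a,b]$. Below, $f$ ranges over the functions admissible in Proposition \ref{pro:main}.

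\smallskip
\noindent\textbf{Proof of (i)}. By \eqref{eq:subplan}, $\log\rho_t(\gamma_t)$ is $\ppi$-integrable on $\Gamma$, and
\[
\mathcal E_f(t)=\int f\log f\,\d\ppi+\int f\,\log\rho_t(\gamma_t)\,\d\ppi .
\]
The function $\mathcal E_f(t)-\frac K2t^2\int|\dot\gamma|^2f\,\d\ppi$ is convex and lower semicontinuous on $[0,1]$, hence continuous. As $f$ is arbitrary, $\log\rho_t(\gamma_t)-\frac K2t^2|\dot\gamma|^2$ is convex on $\mathbb Q\cap[0,1]$ for a.e.\ $\gamma\in\Gamma$.

Let $\ell_\gamma$ be the continuous extension of $t\mapsto\log\rho_t(\gamma_t)$ from $\mathbb Q\cap(0,1)$ to $[0,1]$. Convexity gives
\begin{equation}\label{eq:dom}
\sup_t|\ell_\gamma(t)|\leq c\Big(|K||\dot\gamma|^2+\sum_{s\in\{0,\frac12,1\}}|\log\rho_s(\gamma_s)|\Big)
\end{equation}
with $c$ universal. By dominated convergence and continuity of $\mathcal E_f$, we have $\int f\ell_\gamma(t)\,\d\ppi=\int f\log\rho_t(\gamma_t)\,\d\ppi$ for every $t\in[0,1]$. This proves the first claim. Taking one-sided derivatives and using \eqref{eq:main}, we get $\int f\ell'_\gamma(t\pm)\,\d\ppi=-\int f\,\Delta v_t(\gamma_t)\,\d\ppi$ for $t\in(a,b)$, which proves the second.

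\smallskip
\noindent\textbf{The remainder is non-negative}. Define the signed measure $\sg_\gamma$ on $(a,b)$ by \eqref{eq:ray}. We have $\mathcal E_f''=\int f\ell_\gamma''\,\d\ppi$. The functions $\A_\sigma\rho_t^f$ are uniformly bounded and converge to $\rho_t^f$ in $L^2(\mm)$. So the absolutely continuous part of $\G(v_t)$ contributes $\int(|\Hess v_t|^2+\ric(\nabla v_t))\rho^f_t\,\d\mm$ to the limit in \eqref{eq:main}. Subtracting it leaves
\begin{equation}\label{eq:sing}
\int f\int\chi\,\d\sg_\gamma\,\d\ppi=\lim_{\sigma\downarrow0}\int_a^b\chi(t)\int\A_\sigma\rho^f_t\,\d\Ric^s(\nabla v_t)\,\d t\qquad\forall\chi\in C_c(a,b).
\end{equation}
By homogeneity, $f$ need not be normalized here. Since $\Ric^s\geq0$, it follows that $\sg_\gamma\geq0$ for a.e.\ $\gamma\in\Gamma$.

\smallskip
\noindent\textbf{Proof of (iii)}. Let $g\geq0$ be bounded and Lipschitz, and let $\chi\in C_c(a,b)$ be non-negative. Write $\chi$ as a finite sum of continuous functions $\chi_i\geq0$, each supported within distance $\eps$ of a time $t_i$. Put $f_i(\gamma)=g(\gamma_{t_i})1_\Gamma(\gamma)$. For $t\in{\rm supp}\,\chi_i$ and $\gamma\in\Gamma$ we have $|f_i(\gamma)-g(\gamma_t)|\leq C\Lip(g)\eps$, and thus $|\rho_t^{f_i}-g\rho_t^\Gamma|\leq C\Lip(g)\eps$. Moreover, for every $x$,
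\[
|\A_\sigma(g\rho_t^\Gamma)-g\,\A_\sigma\rho_t^\Gamma|(x)\leq C\,\A_\sigma\big(|g-g(x)|\big)(x)\to0\qquad\text{as }\sigma\downarrow0 .
\]
Apply \eqref{eq:sing} to each pair $(f_i,\chi_i)$, sum over $i$, and let $\eps\downarrow0$. We obtain
\[
\int_\Gamma\int g(\gamma_t)\chi(t)\,\d\sg_\gamma(t)\,\d\ppi=\lim_{\sigma\downarrow0}\int_a^b\chi(t)\int g\,\A_\sigma\rho_t^\Gamma\,\d\Ric^s(\nabla v_t)\,\d t .
\]
The products $g\chi$ span a dense subspace of $L^1$ of any finite measure on $\X\times(a,b)$, and $\A_\sigma\rho_t^\Gamma$ is uniformly bounded. This proves the weak$^*$ convergence and \eqref{eq:super}.

\smallskip
\noindent\textbf{Proof of (ii)}. Choosing $\xi=1_{\X\setminus\Z}$ in \eqref{eq:super} shows that $\sg_\gamma$ is concentrated on $\{t:\gamma_t\in\Z\}$. Since $\mu_t(\Z)=0$ for all $t$, Fubini's theorem shows that this set is negligible for $\ppi$-a.e.\ $\gamma$.
\end{proof}

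Part (i) contains the Jacobian equation for the optimal map:
\[
\rho_0(\gamma_0)=\rho_1(\gamma_1)\exp\Big(\int_0^1\Delta\varphi_t(\gamma_t)\,\d t\Big)\qquad\text{for $\ppi$-a.e. }\gamma .
\]
If the Ricci tensor of $\X$ is absolutely continuous, we can take $\Z=\emptyset$. Then (ii) is the classical equation \eqref{eq:ray-smooth}.

\section{On the Hessian of the entropy}\label{sec:entropy}

Fix $[a,b]\subset(0,1)$. Let $(\Gamma_j)$ be disjoint sets, regular on $[a,b]$, whose union has full $\ppi$-measure, and let $v_t^j$ be their regularized potentials. For a.e.\ $t\in(a,b)$ define
\begin{equation}\label{eq:ricterm}
\int\rho_t\,\d\Ric(\nabla\varphi_t):=\int\ric(\nabla\varphi_t)\,\d\mu_t+\sum_j\int\hat\rho_t^{\Gamma_j}\,\d\Ric^s(\nabla v_t^j).
\end{equation}
By \eqref{eq:super}, the sum is the density of the measure $\int\sg_\gamma\,\d\ppi$. It therefore does not depend on any of the choices made, and \eqref{eq:ricterm} defines a function $\mathscr R(t)$ for a.e.\ $t\in(0,1)$. By the last claim of Proposition \ref{pro:main}, $\mathscr R(t)\geq KW_2^2(\mu_0,\mu_1)$.

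\begin{Theorem}[Otto--Villani formula]\label{thm:ov}
Assume that $\mu_0,\mu_1$ have finite entropy. Then $\mathcal E(t):=\Ent(\mu_t)$ belongs to $C([0,1])\cap W^{2,1}_{\rm loc}(0,1)$, and
\[
\mathcal E'(t)=-\int\Delta\varphi_t\,\d\mu_t\quad\forall t\in(0,1),\qquad
\mathcal E''(t)=\int|\Hess\varphi_t|^2\,\d\mu_t+\mathscr R(t)\quad\text{for a.e. }t .
\]
\end{Theorem}

\begin{proof}
The entropy is finite at the times $0,\frac12,1$, so the right-hand side of \eqref{eq:dom} is $\ppi$-integrable. Hence $\mathcal E=\int\ell_\gamma\,\d\ppi$ is continuous, and $\mathcal E''=\int\ell_\gamma''\,\d\ppi$ as locally finite measures on $(0,1)$. By \eqref{eq:ray} and \eqref{eq:super}, this measure is absolutely continuous with the stated density. Semiconvexity allows us to take one-sided derivatives under the integral sign, so Theorem \ref{thm:ray}(i) gives the formula for $\mathcal E'$.
\end{proof}

We can now compute the deficit in the inequality that defines the curvature-dimension condition. This also gives dimension-free $L^2$ bounds on the Hessian.

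\begin{Corollary}
Assume that $\mu_0,\mu_1$ have finite entropy. Put $W=W_2(\mu_0,\mu_1)$ and ${\sf g}(s,t)=\min\{s(1-t),t(1-s)\}$. Then for every $s\in(0,1)$,
\[
(1-s)\mathcal E(0)+s\,\mathcal E(1)-\frac K2s(1-s)W^2-\mathcal E(s)=\int_0^1{\sf g}(s,t)\Big(\int|\Hess\varphi_t|^2\,\d\mu_t+\mathscr R(t)-KW^2\Big)\d t .
\]
The left-hand side vanishes if and only if, for a.e.\ $t$, $\Hess\varphi_t=0$ $\mu_t$-a.e.\ and $\mathscr R(t)=KW^2$. If $K>0$, $\mm(\X)=1$ and $\mu_0=\mm$, then
\[
\int_0^1(1-t)\int|\Hess\varphi_t|^2\,\d\mu_t\,\d t\leq\Ent(\mu_1)-\frac K2W_2^2(\mu_1,\mm).
\]
\end{Corollary}

\begin{proof}
The identity is Green's representation of $\mathcal E$ on $[0,1]$, and the equality case follows from $\mathscr R\geq KW^2$. In the last situation $\mathcal E\geq0=\mathcal E(0)$. Hence $\mathcal E'(0+)\geq0$ and $\mathcal E(1)\geq\int_0^1(1-t)\mathcal E''(t)\,\d t$.
\end{proof}

The singular terms in these formulas do occur. On $(\R,|\cdot|,e^{-|x|}\d x)$ one has $\Ric(\nabla f)=2f'(0)^2\delta_0$. For a translation with speed $c\neq0$, the function $\ell_\gamma(t)$ equals $|\gamma_t|$ up to a constant. So $\sg_\gamma$ is an atom of mass $2|c|$ at the time when $\gamma$ crosses the origin.

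In infinite dimension, absolute continuity is needed at both endpoints. Let $\mm$ be a centered non-degenerate Gaussian measure on an infinite-dimensional Hilbert space, and transport $\mm$ by $x\mapsto2x$. The potential is $\varphi_0=|x|^2/2$. Its Hessian is the identity, which is not Hilbert--Schmidt, so Theorem \ref{thm:1} fails.

On $\RCD(K,N)$ spaces with $N<\infty$, one endpoint is enough. Indeed, $\mu_0\ll\mm$ implies $\mu_t\ll\mm$ for all $t<1$ \cite{GRS}, and our results apply on every interval $[0,b]$ with $b<1$. Taking $\mu_1$ to be a Dirac mass then gives the Raychaudhuri equation for the squared distance from a point. This is the identity underlying the Bishop--Gromov and Laplacian comparison theorems.

\end{document}
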